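\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{theorem}\textbf{(\thetheorem)}\ }

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\val}{val}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
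\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fb}{\mathfrak b}

\title{Graded local cohomology and\\ recursively presented modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which modules occur as local cohomology.
Over a ring $A$ essentially of finite type over a field or over $\ZZ$, a module is a local cohomology module of a finite module over a finitely generated $A$-algebra if and only if it is recursively presented.
It follows that the vanishing of local cohomology is undecidable.
We also show that the support of local cohomology need not be closed, even for a normal Gorenstein local domain.
\end{abstract}

\section{Introduction}

This paper starts from the equivariant local duality of Hashimoto and Ohtani \cite{HO}.
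We study local cohomology along a closed subscheme which is stable under the group, but is not the smallest such subscheme.

Let $R$ be a positively graded Cohen--Macaulay ring of dimension $d$ whose degree zero part is Gorenstein local, and let $\fM$ be its graded maximal ideal.
Graded local duality gives
\[
H^i_{\fM}(M)\cong \Ext_R^{d-i}(M,\omega_R)^\vee
\]
for every finite graded module $M$, where $(?)^\vee$ is the graded Matlis dual.
In \cite[Theorem~4.18]{HO} this is extended from $\mathbb G_m$ to a group scheme $G$, with $V(\fM)$ replaced by the minimal closed $G$-subscheme of a $G$-local $G$-scheme.
Thus local cohomology along the smallest stable subscheme is controlled by one coherent module.

For other ideals $I$, the basic questions are the four problems of Huneke \cite{Huneke}.
They ask when $H^i_I(M)$ is zero, when it is finitely generated, when it is artinian, and when it has finitely many associated primes.
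For a regular ring $R$ containing a field there is a good theory of $H^i_I(R)$ \cite{HS,Ly1,Ly2}, and for a polynomial ring its vanishing can be decided by an algorithm \cite{Ly2,Walther}.
For singular rings, there are examples with infinite dimensional socle \cite{Hartshorne}, with infinitely many associated primes \cite{Singh,Katzman,SS}, and with irregular vanishing of graded components \cite{CH,CCHS}.

These examples leave open a weaker finiteness question: is the support of $H^i_I(M)$ always closed?
Equivalently, does it have only finitely many minimal primes?
See \cite{HKM} and the survey \cite{Hochster}.
Huneke, Katz, and Marley proved this when $I$ has cohomological dimension at most two, and over local rings of dimension at most four \cite{HKM}.
In positive characteristic, it holds for $H^i_I(R)$ when $R$ is a hypersurface \cite{HN,KZ} or a complete intersection of codimension two \cite{GZ}.

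We answer a more general question, namely which modules occur at all.
A module is {\em recursively presented} if it has countably many generators and its relations can be listed by an algorithm, see (\ref{rp}).

\begin{maintheorem}
Let $A$ be a ring essentially of finite type over a field or over $\ZZ$.
For an $A$-module $L$, the following are equivalent.
\begin{description}
\item[(i)] $L$ is recursively presented.
\item[(ii)] $L\cong H^i_I(M)$ for some $i$, some ideal $I$ of a finitely generated $A$-algebra $R$, and some finite $R$-module $M$.
\item[(iii)] $L\cong H^2_{(x_1,\ldots,x_6)}(M)$ for a finite graded module $M$ over a polynomial ring $A[x_1,\ldots,x_n]$, and this local cohomology is concentrated in degree zero.
\end{description}
If $A$ is a regular domain, they are also equivalent to the following.
\begin{description}
\item[(iv)] $L\cong H^i_I(R)$ for some $i$ and some homogeneous ideal $I$ of a positively graded Gorenstein ring $R$ with $R_0=A$, and this local cohomology is concentrated in a single degree.
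\end{description}
If $A$ is a smooth domain over an infinite field, then $R$ in {\bf (iv)} can be taken to be a normal domain.
\end{maintheorem}

So once we leave the setting of local duality, the only general restriction on the underlying $A$-module is that it has a computable presentation.
In particular, the closed support question has a negative answer in every characteristic, even for complete normal Gorenstein local domains (Corollary~\ref{support}).
We are not aware of an earlier counterexample.
Moreover, no algorithm decides any of the four properties in Huneke's problems (Corollary~\ref{undecidable}).
Our method does not settle the closed support question for complete intersections.

Several ideas used here come from earlier work.
Modules of finite length were realized as local cohomology at the maximal ideal by Rao \cite{Rao} and by Evans and Griffith \cite{EG}, and we follow their use of syzygies and Bourbaki ideals.
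The use of Segre products to select graded components goes back to the K\"unneth formula of Goto and Watanabe \cite{GW}.
Line bundles on projective varieties were used to construct irregular local cohomology in \cite{CH,CCHS}.
The form of the theorem is modelled on Higman's embedding theorem \cite{Higman} and on the description of the homology of finitely presented groups in \cite{BDM}.
Encoding the counter machines of Minsky \cite{Minsky} by monomials is a standard device, see \cite{MM,KS}.
The new step is to express the zero tests of such a machine by coherent cohomology, with no unwanted contribution from any twist.

In section~2, we fix the terminology and prove that local cohomology is recursively presented.
In section~3, we use counter machines to write a recursively presented module as the quotient of a finite module over a polynomial ring by finitely many submodules over coordinate subrings.
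In section~4, we realize such a quotient as local cohomology, and deduce the undecidability.
Section~5 treats Gorenstein rings.
In section~6, we give an explicit graded example of non-closed support, in dimension six and with a three-generated ideal.
It can be read directly after section~2.

\section{Preliminaries}

\para
Rings are commutative and noetherian, and $\NN=\{0,1,2,\ldots\}$.
Projective spaces, products of schemes, and unadorned tensor products are taken over the base ring $A$.
A positively graded ring is a graded ring $R=\bigoplus_{m\geq0}R_m$, and we put $R_+=\bigoplus_{m>0}R_m$.
If $R_0=A$, then a graded $R$-module concentrated in a single degree is killed by $R_+$.
Its support in $\Spec R$ is then its support in $\Spec A=V(R_+)$, and the same holds for associated primes.

\para\label{rp}
An $A$-module $L$ is {\em recursively presented} if there are $a_1,\ldots,a_s\in A$ and a recursively enumerable set of finite sums $\sum_nf_ng_n$, with $f_n\in\ZZ[t_1,\ldots,t_s]$, such that $L$ is the quotient of the free module $\bigoplus_{n\in\NN}Ag_n$ by the corresponding elements $\sum_nf_n(a_1,\ldots,a_s)g_n$.
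This property is preserved by base change.

\begin{lemma}\label{normal-form}
Let $L$ be recursively presented.
Then there are $a_1,\ldots,a_s\in A$ and primitive recursive functions $\lambda(n)$, $\iota(n,j)$, and $\alpha_1(n,j),\ldots,\alpha_s(n,j)$ such that $L$ is the quotient of $\bigoplus_nAg_n$ by the elements
\[
\rho_n=\sum_{0\leq j<\lambda(n)}a_1^{\alpha_1(n,j)}\cdots a_s^{\alpha_s(n,j)}\,g_{\iota(n,j)}\qquad(n\in\NN).
\]
\end{lemma}

\begin{proof}
Include $-1$ among the $a_h$.
Then each relation is a finite sum, with repetitions, of monomials in the $a_h$ times generators.
Take a machine which lists the relations in this form.
Let $\rho_n$ be the relation which it finishes printing at step $n$, or the empty sum if there is none.
The result of running a machine for $n$ steps is a primitive recursive function of $n$.
\end{proof}

\begin{proposition}\label{necessity}
Let $A$ be essentially of finite type over a field or over $\ZZ$.
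Let $R$ be a finitely generated $A$-algebra, $I$ an ideal of $R$, and $M$ a finite $R$-module.
Then $H^i_I(M)$ is a recursively presented $A$-module.
\end{proposition}

\begin{proof}
The triple $(R,I,M)$ is described by finitely many elements of $A$.
It is therefore obtained by base change along a flat homomorphism $A'\to A$, where $A'$ is a finitely generated ring.
Indeed, if $A$ is essentially of finite type over a field, we first descend to a finitely generated subfield, and what remains is a localization of a finitely generated ring.
Local cohomology commutes with flat base change, so we may assume that $A=\ZZ[a_1,\ldots,a_s]$.

Now $M$ is finitely presented over a polynomial ring over $\ZZ$.
The elements of the \v Cech complex of $M$ on generators of $I$ are represented by finite expressions.
The module operations and the differential are computable on these expressions.
The expressions representing zero can be listed, by searching for a derivation from the defining relations.
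Hence we can list the $i$-cocycles $z_0,z_1,\ldots$, and also the finite sums $\sum f_n(a_1,\ldots,a_s)z_n$ which are coboundaries.
This is a recursive presentation of $H^i_I(M)$.
\end{proof}

\para\label{cech}
Let $T$ be a positively graded ring generated by $T_1$ over $T_0=A$.
Let $J\subset T_+$ be a homogeneous ideal, and put $U=\Proj T\setminus V(J)$.
For any graded $T$-module $M$, finite or not, we have
\begin{equation}\label{cech.eq}
H^{j+1}_J(M)\cong\bigoplus_{m\in\ZZ}H^j(U,\widetilde M(m))\qquad(j\geq1),
\end{equation}
since both sides are computed by the same \v Cech complex.
The kernel and the cokernel of $M\to\bigoplus_mH^0(U,\widetilde M(m))$ are $H^0_J(M)$ and $H^1_J(M)$.

\para\label{kunneth}
Let $\cH$ and $\cH'$ be quasi-coherent sheaves on separated $A$-schemes $Z$ and $Z'$ of finite type.
Assume that $\cH'$ and all its cohomology modules are flat over $A$.
Then the K\"unneth formula
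\[
H^*(Z\times Z',\cH\boxtimes\cH')\cong H^*(Z,\cH)\otimes H^*(Z',\cH')
\]
holds.
We use it for line bundles on projective spaces, and for the sheaves $\Omega^c(m)$ on $\PP^N$ with $0<c<N$.
By Bott's formula \cite[Th\'eor\`eme~1.1]{Deligne}, the modules $H^j(\PP^N,\Omega^c(m))$ are projective over $A$.
They vanish unless $j=0$ and $m>0$, or $j=c$ and $m=0$, or $j=N$ and $m<0$.
Moreover, $H^c(\PP^N,\Omega^c)=A$.

\para\label{bertini}
We also need a Bertini theorem.
Let $X$ be a smooth quasi-projective variety over an infinite field, with an ample line bundle $\cO(1)$.
Let $\cV$ be a vector bundle of rank $\rho\geq2$.
For $m\gg0$, some finite dimensional space of sections of $\cV(m)$ spans the $1$-jets of $\cV(m)$ at every geometric point.
In any characteristic, $\rho-1$ general members of this space are transversal to the rank stratification, by a dimension count, see \cite{Kleiman}.
So the locus $Z$ where they are dependent is empty or of pure codimension two, and its non-smooth locus has codimension at least four in $Z$.
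There is an exact sequence
\[
0\to\cO(-m)^{\rho-1}\to\cV\to\cI_Z\otimes(\det\cV)((\rho-1)m)\to0.
\]

\section{The module of a counter machine}

\para
A {\em machine} over $A$ with $r$ counters has a finite set $\Sigma$ of states, one of which is the final state $\infty$.
A {\em configuration} is a symbol $[\sigma,\nu]$ with $\sigma\in\Sigma$ and $\nu\in\NN^r$.
Let $F$ be the free $A$-module on the configurations, and let $\epsilon_1,\ldots,\epsilon_r$ be the unit vectors of $\NN^r$.

Each state $\sigma\neq\infty$ carries exactly one instruction, of one of two kinds.
An {\em increment} of the counter $i$ is the rule
\begin{equation}\label{inc.eq}
[\sigma,\nu]\longrightarrow[\sigma',\nu+\epsilon_i].
\end{equation}
A {\em test} of the counter $i$ is the rule
\begin{equation}\label{test.eq}
[\sigma,\nu]\longrightarrow
\begin{cases}
\sum_{\tau\in\Sigma}c_\tau[\tau,\nu-\epsilon_i]&\text{if $\nu_i>0$},\\
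c\,[\sigma',\nu]&\text{if $\nu_i=0$}.
\end{cases}
\end{equation}
Here $i$, $\sigma'\in\Sigma$, and $c,c_\tau\in A$ depend only on $\sigma$.
The configurations appearing on the right with nonzero coefficient are the {\em successors} of $[\sigma,\nu]$.
The machine is {\em terminating} if there is no infinite chain of successors, starting from any configuration whatever.

Let $K\subset F$ be the submodule spanned by the differences of the two sides of all the rules.
Let $F_\infty$ be the span of the configurations $[\infty,\nu]$.

\begin{lemma}\label{value}
If the machine is terminating, then there is an $A$-linear projection $\val:F\to F_\infty$ with kernel $K$.
\end{lemma}

\begin{proof}
Let $\val$ be the identity on $F_\infty$.
For $\sigma\neq\infty$, define $\val[\sigma,\nu]$ to be the value of the right side of its rule.
This is a valid definition by well-founded induction, and $\val(K)=0$.
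The same induction shows that $x-\val x\in K$ for every configuration $x$.
\end{proof}

\para\label{loops}
We call a test {\em ordinary} if both right sides in (\ref{test.eq}) are single configurations with coefficient one.
A {\em loop block} is a collection of states with increments and ordinary tests, with an entry and an exit, built by the following operations.
\begin{description}
\item[(a)] A single increment is a loop block.
\item[(b)] Two loop blocks run in succession form a loop block.
\item[(c)] If $\Pi$ is empty, or is a loop block not involving the counter $i$, then ``while $\nu_i>0$, decrease $\nu_i$ by one and run $\Pi$'' is a loop block.
\end{description}
By induction on the construction, a loop block reaches its exit from each of its states and for all values of the counters.

Loop blocks can clear a counter, and can copy a counter with the help of an auxiliary one.
So they can carry out the loop programs of Meyer and Ritchie, which compute every primitive recursive function \cite{MR}.
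Thus for a primitive recursive function $f$ and indices $j,i_1,\ldots,i_p$, there is a loop block performing the assignment $\nu_j:=f(\nu_{i_1},\ldots,\nu_{i_p})$.
Apart from $\nu_j$, it changes only auxiliary counters of its own, whose initial values are irrelevant.

\begin{lemma}\label{machine}
Let $\rho_n$ be as in {\rm Lemma~\ref{normal-form}}.
There is a terminating machine with a state $\sigma_0$ such that, if we identify $g_n$ with $[\infty,n\epsilon_1]$, then $\val[\sigma_0,\nu]=\rho_{\nu_1}$ for every $\nu\in\NN^r$.
\end{lemma}

\begin{proof}
The machine uses the counters $1,\ldots,s+2$, together with auxiliary counters.
Starting at $\sigma_0$, it passes through five stages.

First, a loop block performs $\nu_2:=\lambda(\nu_1)$, and exits to a state $\tau$.

Second, $\tau$ carries the test
\[
[\tau,\nu]\longrightarrow
\begin{cases}
[\tau,\nu-\epsilon_2]+[\tau',\nu-\epsilon_2]&\text{if $\nu_2>0$},\\
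0&\text{if $\nu_2=0$}.
\end{cases}
\]
Thus $[\tau,\nu]$ has the same value as $\sum_{0\leq j<\nu_2}[\tau',(\nu_1,j,\nu_3,\ldots,\nu_r)]$.

Third, starting at $\tau'$, loop blocks perform $\nu_{2+h}:=\alpha_h(\nu_1,\nu_2)$ for $h=1,\ldots,s$, and then $\nu_1:=\iota(\nu_1,\nu_2)$.
They exit to a state $\tau_1$.

Fourth, for $h=1,\ldots,s$, the state $\tau_h$ carries the test
\[
[\tau_h,\nu]\longrightarrow
\begin{cases}
a_h[\tau_h,\nu-\epsilon_{2+h}]&\text{if $\nu_{2+h}>0$},\\
[\tau_{h+1},\nu]&\text{if $\nu_{2+h}=0$}.
\end{cases}
\]
This stage multiplies the value by $\prod_ha_h^{\nu_{2+h}}$.

Fifth, starting at $\tau_{s+1}$, loop blocks clear all the counters except the first, and exit to $\infty$.

The formula for $\val[\sigma_0,\nu]$ follows by combining the stages.
A chain of successors never returns to an earlier stage, and it stays in each stage only finitely long.
So the machine is terminating.
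\end{proof}

\para\label{Bi}
Put $B=A[y_1,\ldots,y_r]$.
For $1\leq i\leq r$, let $B_i=A[y_l\mid l\neq i]$ be the subring obtained by omitting $y_i$.

\begin{proposition}\label{presentation}
Let $L$ be a recursively presented $A$-module.
Then there are $r\geq1$, a finite $B$-module $Q$, elements $q_1,\ldots,q_p\in Q$, and indices $i_1,\ldots,i_p$ such that
\begin{equation}\label{presentation.eq}
L\cong Q/(B_{i_1}q_1+\cdots+B_{i_p}q_p)
\end{equation}
as $A$-modules.
\end{proposition}

\begin{proof}
Take the machine of Lemma~\ref{machine}.
Identify $F$ with the free $B$-module on symbols $e_\sigma$ $(\sigma\in\Sigma)$, by $[\sigma,\nu]=y^\nu e_\sigma$.
The relations given by an increment (\ref{inc.eq}) span $B(e_\sigma-y_ie_{\sigma'})$.
Those given by a test (\ref{test.eq}) span
\[
B\Bigl(y_ie_\sigma-\sum_\tau c_\tau e_\tau\Bigr)+B_i(e_\sigma-ce_{\sigma'}).
\]
By Lemma~\ref{value}, $F/K\cong F_\infty=Be_\infty$.
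Dividing further by $By_ie_\infty$ for $2\leq i\leq r$ leaves the free module on the $g_n$.
Dividing by $Be_{\sigma_0}$ then imposes exactly the relations $\rho_n$, by Lemma~\ref{machine}.
So the resulting quotient of $F$ is $L$.

Let $Q$ be the quotient of $F$ by all the $B$-submodules just listed.
Let the $q_j$ be the images of the elements $e_\sigma-ce_{\sigma'}$, one for each test.
\end{proof}

\section{The realization theorem and undecidability}

\begin{theorem}[Realization]\label{realization}
Let $A$ be a noetherian ring, and $L$ a recursively presented $A$-module.
Then there are a standard graded polynomial ring $S$ over $A$, an ideal $I$ generated by six of its variables, and a finite graded $S$-module $M$, such that $H^2_I(M)$ is concentrated in degree zero and is isomorphic to $L$.
\end{theorem}

\begin{proof}
Write $L$ as in (\ref{presentation.eq}), and choose generators $q'_1,\ldots,q'_{p'}$ of the $B$-module $Q$.
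Put
\[
S=A[x_{ab},w_{lab}\mid 0\leq a\leq2,\ 0\leq b\leq1,\ 1\leq l\leq r],
\]
with all variables of degree one, and let $I$ be generated by the six variables $x_{ab}$.
Put $P=B[u_0,u_1,u_2,v_0,v_1]$, graded by the degree in $v_0,v_1$.
For $0\leq i\leq r$, define a graded homomorphism $\phi_i:S\to P$ by
\[
\phi_i(x_{ab})=u_av_b,\qquad
\phi_i(w_{lab})=
\begin{cases}
0&\text{if $l=i$ and $a>0$},\\
y_lu_av_b&\text{otherwise}.
\end{cases}
\]
After the substitution $(u_0,u_1,u_2)=(1,0,0)$, all the $\phi_i$ give the same homomorphism $S\to B[v_0,v_1]$.
Through it, $D=Q[v_0,v_1]$ is a graded $S$-module.
For $q\in Q$, the map
\[
\theta_q:P\to D,\qquad f\mapsto f|_{u=(1,0,0)}\cdot q
\]
is then $S$-linear, whichever $\phi_i$ is used to make $P$ an $S$-module.

For $1\leq i\leq r$, put $E_i=\phi_i(S)$.
Let $E_0$ be the ideal of $\phi_0(S)$ generated by $u_0v_0$ and $u_0v_1$.
These are finite graded $S$-modules.
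Define
\[
E=\bigoplus_{j=1}^pE_{i_j}\oplus\bigoplus_{j=1}^{p'}E_0,
\]
and let $\theta:E\to D$ be the map with components $\theta_{q_j}$ and $\theta_{q'_j}$.
Let $M$ be the kernel of $\theta$.
It is a finite graded $S$-module.

To compute $H^2_I(M)$, regard these modules as graded modules over $A[x_{ab}]$, and take the associated quasi-coherent sheaves.
They are sheaves on the Segre variety $X=\PP^2\times\PP^1\subset\PP^5$.
Let $\ell=\{(1:0:0)\}\times\PP^1$, and let $\cL\cong\cO(-1,0)$ be the ideal sheaf of the divisor $u_0=0$.
This divisor does not meet $\ell$.

On the chart $x_{ab}\neq0$, the sheaf of $E_i$ for $i\geq1$ is the $\cO_X$-algebra generated by $y_iu_0/u_a$ and the $y_l$ with $l\neq i$.
Hence we have
\[
\widetilde E_i=\bigoplus_{\nu\in\NN^r}\cL^{\nu_i}y^\nu\quad(i\geq1),\qquad
\widetilde E_0=\bigoplus_{\nu\in\NN^r}\cL\,y^\nu,\qquad
\widetilde D=Q\otimes\cO_\ell.
\]
The map $\widetilde E\to\widetilde D$ is surjective, because $\cL$ is the unit ideal near $\ell$ and the $q'_j$ generate $Q$.

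For every $m\in\ZZ$, the sheaf $\widetilde E(m)$ is a direct sum of line bundles $\cO(m-c,m)$ with $c\geq0$.
By the K\"unneth formula,
\[
H^1(X,\cO(m-c,m))=H^0(\PP^2,\cO(m-c))\otimes H^1(\PP^1,\cO(m))=0,
\]
since the first factor vanishes for $m<0$ and the second for $m\geq0$.
So (\ref{cech.eq}) gives
\[
H^2_I(M)_m\cong H^1(X,\widetilde M(m))\cong
\Coker\bigl(H^0(X,\widetilde E(m))\to Q\otimes H^0(\PP^1,\cO(m))\bigr).
\]

If $m<0$, the target is zero.
If $m>0$, then $H^0(X,\widetilde E_0(m))$ contains $u_0^mf$ for every $f\in B[v_0,v_1]$ of degree $m$.
So the summands $\widetilde E_0$ already map onto the target.
Finally, let $m=0$.
Since $H^0(X,\cL^c)=0$ for $c>0$, we have $H^0(X,\widetilde E_0)=0$ and $H^0(X,\widetilde E_i)=B_i$ for $i\geq1$.
The cokernel is therefore $Q/\sum_jB_{i_j}q_j\cong L$.
\end{proof}

Together with Proposition~\ref{necessity}, this proves the equivalence of {\bf (i)}, {\bf (ii)}, and {\bf (iii)} in the Main Theorem.

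\begin{remark}\label{trivial-extension}
The module $M$ can be replaced by a ring.
Indeed, let $R=S\ltimes M_{\geq1}$ be the trivial extension.
Then $H^2_{IR}(R)\cong L$, since $H^2_I(S)=0$.
The index two cannot be lowered, because $H^0_I(M)$ and $H^1_I(M)$ always have finitely many associated primes \cite{BL}.
\end{remark}

\begin{corollary}\label{groups}
An abelian group is isomorphic to a local cohomology module of a finitely generated ring if and only if it is recursively presented.
\end{corollary}

\begin{proof}
Take $A=\ZZ$ in Proposition~\ref{necessity} and Remark~\ref{trivial-extension}.
\end{proof}

\begin{corollary}\label{undecidable}
Fix a field $k$.
Consider as input a matrix over $k[x_1,\ldots,x_n]$, with $n\geq6$ and with coefficients in the prime field.
Let $M$ be its cokernel, and put $H=H^2_{(x_1,\ldots,x_6)}(M)$.
None of the following properties can be decided by an algorithm.
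\begin{description}
\item[(i)] $H=0$.
\item[(ii)] $H$ is finitely generated.
\item[(iii)] $H$ is artinian.
\item[(iv)] $H$ has finitely many associated primes.
\item[(v)] $H$ has closed support.
\end{description}
Moreover, the problem {\bf (i)} is $\Pi^0_2$-complete.
\end{corollary}

\begin{proof}
Let $A$ be $k$ or $k[a,b]$, and suppose that the relations of $L$ have coefficients in the prime field or in the polynomial ring over it.
From an algorithm listing the relations, the constructions of Lemma~\ref{normal-form}, section~3, and Theorem~\ref{realization} produce a presentation matrix of $M$ effectively.
The kernel of $\theta$ is computed by elimination over the prime field.

Let $W\subset\NN$ be a recursively enumerable set, given by a machine which lists it.
Take $A=k$, and let $L$ have the generators $g_n$ and the relations $g_n=0$ for $n\in W$.
Then {\bf (i)} holds if and only if $W=\NN$.
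Each of {\bf (ii)} and {\bf (iii)} holds if and only if $\NN\setminus W$ is finite.

Next take $A=k[a,b]$.
Let $g_j$ be killed by $b-a^n$ if the machine prints $n$ at step $j$, and by $1$ if it prints nothing at that step.
The associated primes of this module are the $(b-a^n)$ with $n\in W$.
So each of {\bf (iv)} and {\bf (v)} holds if and only if $W$ is finite.

By Rice's theorem, none of these properties of $W$ is decidable.
The property $W=\NN$ is $\Pi^0_2$-complete \cite{Rogers}.
Finally, {\bf (i)} says that every \v Cech cocycle over the prime field is a coboundary.
This is a $\Pi^0_2$ condition, by the proof of Proposition~\ref{necessity}.
\end{proof}

\section{Gorenstein rings}

\para\label{setting}
In this section, $A$ is a regular domain of finite Krull dimension, and $L$ is a recursively presented $A$-module.
Take $S$, $I$, and $M$ as in Theorem~\ref{realization}.
Let $\cM$ be the coherent sheaf of $M$ on $\PP^n=\Proj S$, and put $U_1=\PP^n\setminus V(I)$.
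By (\ref{cech.eq}), we have $H^1(U_1,\cM)\cong L$.
Adjoining two variables which act on $M$ as zero, we may assume that the support of $\cM$ has codimension at least two.

Let $o$ be the section $(1:0:0:0)$ of $\PP^3$.
Let $\cI$ be its ideal sheaf, and put $U_2=\PP^3\setminus o$.
Then $\cI$ is flat over $A$, and $H^j(\PP^3,\cI)=0$ for all $j$.
On the other hand, $\cI|_{U_2}=\cO$ has free cohomology modules, with $H^0(U_2,\cO)=A$ and $H^1(U_2,\cO)=0$.
Thus for $Y=U_1\times U_2$ we have
\begin{equation}\label{Y.eq}
H^1(Y,\cM\boxtimes\cI)\cong L.
\end{equation}

Put
\[
t=\dim A+n+3,\qquad e=t+1,\qquad N=4t+4.
\]
Define $X=\PP^n\times\PP^3\times\PP^N$, its open subset $U=Y\times\PP^N$, and the sheaf
\[
\cG=\cM\boxtimes\cI\boxtimes\Omega^e.
\]
Let $\cO_X(1)=\cO(d,d,d)$, where $d$ is so large that $H^j(X,\cG(m))=0$ for all $j>0$ and $m>0$.
Put $T=\bigoplus_{m\geq0}H^0(X,\cO_X(m))$.
This is a Segre product of Veronese subrings of polynomial rings over $A$.
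It is a normal Cohen--Macaulay domain, generated by $T_1$ over $A$.
Let $\omega_T$ be its graded canonical module, whose sheaf is $\omega_{X/A}$.
We write $V^\dagger=\Hom_T(V,\omega_T)$.
Let $J\subset T_+$ be a homogeneous ideal defining $X\setminus U$.

\begin{lemma}\label{mcm}
The following hold.
\begin{description}
\item[(i)] $H^j_J(T)=H^j_J(\omega_T)=0$ for $t+2\leq j\leq N$.
\item[(ii)] There is a graded maximal Cohen--Macaulay $T$-module $V$ of rank at least two, such that $H^{2t+3}_J(V)$ is isomorphic to $L$ and concentrated in degree zero, and $H^{2t+3}_J(V^\dagger)=0$.
Its sheaf $\cV$ is locally free, and $\det\cV\cong\cO_X(c)$ for some $c\in\ZZ$.
\end{description}
\end{lemma}

\begin{proof}
Let $\cH$ be a quasi-coherent sheaf on $Y$.
Since $\dim Y\leq t$, it has no cohomology in degrees greater than $t$.
So by (\ref{kunneth}), for $t<j<N$, $0<b<N$, and $m\in\ZZ$, we have
\begin{align}
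H^j(U,\cH\boxtimes\cO(m))&=0,\label{line.eq}\\
H^j(U,\cH\boxtimes\Omega^b(m))&=
\begin{cases}
H^{j-b}(Y,\cH)&\text{if $m=0$},\\
0&\text{if $m\neq0$}.
\end{cases}\label{omega.eq}
\end{align}
Assertion {\bf (i)} follows from (\ref{line.eq}) and (\ref{cech.eq}).

Put $\Gamma=\bigoplus_{m\in\ZZ}H^0(X,\cG(m))$.
It vanishes in degrees $m\leq0$, and so it is a finite $T$-module.
We claim that $H^j(X,\cG(m))=0$ for $0<j<N$ and all $m$.
For $m>0$ this is the choice of $d$.
For $m=0$ it holds because $\cI$ has no cohomology on $\PP^3$.
For $m<0$ it holds because $\Omega^e(md)$ has cohomology only in degree $N$.
By (\ref{cech}), $H^j_{T_+}(\Gamma)=0$ for $j\leq N$.

Each graded maximal ideal $\fM$ of $T$ contains $T_+$ and has height at most $t+N+1$.
We have just seen that $\Gamma_\fM$ has depth at least $N+1$.
Take a graded exact sequence
\begin{equation}\label{syzygy.eq}
0\to V\to P_{t-1}\to\cdots\to P_0\to\Gamma\to0
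\end{equation}
with each $P_j$ finite free.
Enlarging $P_{t-1}$, we may assume that $V$ has rank at least two.
By the depth lemma, $V_\fM$ is maximal Cohen--Macaulay for every such $\fM$.
Hence $V$ is maximal Cohen--Macaulay, by the graded case of \cite[Corollary~4.2]{HO}.
As $X$ is regular, $\cV$ is locally free.
The support of $\cG$ has codimension at least two, so (\ref{syzygy.eq}) shows that $\det\cV$ is a power of $\cO_X(1)$.

By (\ref{cech.eq}), (\ref{omega.eq}), and (\ref{Y.eq}), the module
\[
H^{t+3}_J(\Gamma)\cong\bigoplus_mH^{e+1}(U,\cG(m))
\]
is isomorphic to $L$ and concentrated in degree zero.
By {\bf (i)} and (\ref{syzygy.eq}), it is isomorphic to $H^{2t+3}_J(V)$.

It remains to treat $V^\dagger$.
On $U$, put $\mathbb D=R\mathcal Hom(?,\omega_{X/A})$, and let $\cP$ be the complex of sheaves given by $P_{t-1}\to\cdots\to P_0$.
From (\ref{syzygy.eq}) we get a triangle
\[
\mathbb D\cG\to\mathbb D\cP\to(\mathbb D\cV)[1-t]\to(\mathbb D\cG)[1].
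\]
To prove that $H^{2t+2}(U,(\mathbb D\cV)(m))=0$, it suffices to prove that
\[
H^{3t+1}(U,(\mathbb D\cP)(m))=0\quad\text{and}\quad H^{3t+2}(U,(\mathbb D\cG)(m))=0.
\]
The complex $\mathbb D\cP$ consists of sums of twists of $\omega_{X/A}$, placed in degrees $0,\ldots,t-1$.
So the first group vanishes by (\ref{line.eq}).
The cohomology sheaves of $\mathbb D\cG$ lie in degrees $0,\ldots,t$, since $Y$ is regular of dimension at most $t$.
They have the form $\cH\boxtimes\Omega^{N-e}$.
By (\ref{omega.eq}), no twist of such a sheaf has cohomology in the degrees $2t+2,\ldots,3t+2$, because $N-e=3t+3$.
So the second group vanishes too.
By (\ref{cech.eq}), $H^{2t+3}_J(V^\dagger)=0$.
\end{proof}

\begin{theorem}\label{gorenstein}
Let $A$ be a regular domain of finite Krull dimension, and $L$ a recursively presented $A$-module.
\begin{description}
\item[(i)] There are a positively graded Gorenstein ring $R$ with $R_0=A$, a homogeneous ideal $I$, and an integer $i$, such that $H^i_I(R)$ is concentrated in a single degree and is isomorphic to $L$.
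\item[(ii)] If $A$ is smooth over an infinite field, then $R$ can be taken to be a normal domain.
\end{description}
\end{theorem}

\begin{proof}
We use the notation of (\ref{setting}) and Lemma~\ref{mcm}.

{\bf (i)}
Shift $V$ into positive degrees, and form the trivial extension $R'=T\ltimes V$.
It is Cohen--Macaulay, with canonical module $\omega_{R'}=\Hom_T(R',\omega_T)$.
Shift $\omega_{R'}$ into positive degrees, and put $R=R'\ltimes\omega_{R'}$.
This ring is Gorenstein \cite[Theorem~3.3.6]{BH}.
As a $T$-module, it is $T\oplus V\oplus\omega_T\oplus V^\dagger$, up to shifts of the summands.
By Lemma~\ref{mcm}, $H^{2t+3}_{JR}(R)\cong L$.

{\bf (ii)}
Now $X$ is smooth over an infinite field.
Let $\rho$ be the rank of $V$, and apply (\ref{bertini}) to $\cV$ with $m\gg0$.
We have $V=\bigoplus_jH^0(X,\cV(j))$ and $H^1(X,\cO_X(j))=0$ for all $j$.
So we obtain an exact sequence
\begin{equation}\label{bourbaki.eq}
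0\to F\to V\to\fb(c')\to0,
\end{equation}
where $F=T(-m)^{\rho-1}$, $c'=c+(\rho-1)m$, and $\fb$ is the saturated ideal of the degeneracy locus $Z$.
Since $m$ is large, $V_{-c'}=0$, and hence $\fb_0=0$.
In particular, $Z$ is nonempty and $\fb$ has height two.

Put $R'=T/\fb$, so that $R'_0=A$.
By (\ref{bourbaki.eq}) and the depth lemma, $R'$ is Cohen--Macaulay.
Let $Z^\circ$ be the smooth locus of $Z$.
The punctured cone over $Z^\circ$ is a regular open subset of $\Spec R'$, and its complement has codimension at least two.
Thus $R'$ is normal.
Lemma~\ref{mcm} and (\ref{bourbaki.eq}) give, up to a shift,
\begin{equation}\label{Rprime.eq}
H^{2t+2}_J(R')\cong H^{2t+3}_J(\fb)\cong H^{2t+3}_J(V)\cong L.
\end{equation}
Dualizing (\ref{bourbaki.eq}) gives an exact sequence, again up to shifts,
\[
0\to\omega_T\to V^\dagger\to F^\dagger\to\omega_{R'}\to0,
\]
where $\omega_{R'}=\Ext^2_T(R',\omega_T)$.
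So by Lemma~\ref{mcm},
\begin{equation}\label{omegaprime.eq}
H^{2t+2}_J(\omega_{R'})\cong H^{2t+3}_J(V^\dagger)=0.
\end{equation}

We now pass to a double cover.
Let $\omega$ be the invertible sheaf on $Z^\circ$ defined by $\omega_{R'}$, and put $\cN=\omega^{-1}(m')$.
Take $m'$ so large that $\omega_{R'}(-m')$ lives in positive degrees, and that $\cN$ and $\cN^2$ have finite dimensional spaces of sections spanning their $1$-jets everywhere.
For $f$ and $g$ in these spaces, let $Z'\to Z^\circ$ be the double cover defined by $z^2+fz+g=0$ in the total space of $\cN$.

For a given point of this total space to be a singular point of $Z'$, the pair $(f,g)$ must satisfy $\dim Z^\circ+2$ independent affine linear conditions.
One of them is $2z+f=0$, and the others determine the $1$-jet of $g$.
The total space has dimension $\dim Z^\circ+1$.
Hence $Z'$ is smooth for general $(f,g)$.

Put $R=\bigoplus_jH^0(Z',\cO(j))$.
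Since $R'$ and $\omega_{R'}$ are maximal Cohen--Macaulay $R'$-modules, sections extend across subsets of codimension two, and
\[
R=R'\oplus\omega_{R'}(-m')
\]
as an $R'$-module.
Thus $R$ is Cohen--Macaulay.
It is regular in codimension one, and hence normal.
It is a domain, since it is positively graded and $R_0=A$ is a domain.

Multiplication followed by projection gives a pairing $R\times R\to\omega_{R'}(-m')$.
Over $Z^\circ$, its matrix in the local basis $1,z$ is
$\left(\begin{smallmatrix}0&1\\1&-f\end{smallmatrix}\right)$,
which is invertible.
So the $R$-linear map $R\to\Hom_{R'}(R,\omega_{R'}(-m'))$ is an isomorphism in codimension one.
Both sides are reflexive over $R'$, so it is an isomorphism, and $R$ is Gorenstein.
By (\ref{Rprime.eq}) and (\ref{omegaprime.eq}), $H^{2t+2}_{JR}(R)\cong L$.
\end{proof}

A noetherian positively graded ring is finitely generated over its degree zero part, so {\bf (iv)} implies {\bf (ii)} in the Main Theorem.
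The proof of the Main Theorem is now complete.

\begin{corollary}\label{support}
For every field $k$, there is a Gorenstein local ring $R$ essentially of finite type over $k$, with an ideal $I$, such that some $H^i_I(R)$ has infinitely many minimal primes.
In particular, its support is not closed.
If $k$ is infinite, then $R$ can be taken to be a normal domain.
The completion of $R$ gives a complete example with the same properties.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{gorenstein} to $A=k[a,b]$ and $L=\bigoplus_{n\geq1}A/(b-a^n)$, and localize the resulting graded ring $R$ at $(a,b)+R_+$.
The minimal primes of the local cohomology module are the distinct primes $(b-a^n)+R_+$ for $n\geq1$.
After completion, the module becomes $\bigoplus_{n\geq1}k[[a,b]]/(b-a^n)$.
The Gorenstein property is preserved, and so is normality, by excellence.
\end{proof}

\section{An example of dimension six}

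\para
The rings of section~5 have large dimension.
We end with a small graded example, which does not use machines.

Let $k$ be a field, and put $A=k[a,b]_{(a-1,b-1)}$.
Grade $A[u,v,s,t,y]$ by the degree in $s,t$.
For a unit $c$ of $A$, let $W_c$ be the $A$-span of the six elements
\[
u^2vs,\quad uv^2s,\quad(u^3+cv^3)s,\quad u^2vt,\quad uv^2t,\quad(u^3+cv^3)t.
\]
Inside $A[u,v,s,t,y]$, define
\[
R=A[W_1,yW_a],\qquad I=W_1R,\qquad M=W_bR.
\]
Then $R$ is a graded domain of dimension six, with a unique graded maximal ideal.

\begin{proposition}\label{example}
The ideal $I$ is generated by three elements up to radical, and
\[
H^2_I(M)\cong\bigoplus_{n\geq0}A/(a^nb-1),
\]
concentrated in degree zero.
Hence the support of $H^2_I(M)$ is not closed, and this persists after localizing at the graded maximal ideal.
\end{proposition}

\begin{proof}
The image of $(u^2v:uv^2:u^3+v^3):\PP^1\to\PP^2$ is the nodal cubic $C$ obtained by identifying $(1:0)$ with $(0:1)$.
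The ring $A[W_1]$ is the homogeneous coordinate ring of $X=C\times\PP^1$.
As $X$ is the base change of a projective surface over $k$, the first assertion follows by choosing a homogeneous system of parameters over $k$.

Let $\pi:\PP^1\to C$ be the normalization.
Let $\cL_c$ be the kernel of the surjection from $\pi_*\cO$ to the structure sheaf of the node given by $f\mapsto f(0:1)-cf(1:0)$.
It is invertible, and $\cL_c\cL_{c'}=\cL_{cc'}$.
Since $\pi^*\cO_C(1)=\cO(3)$, the defining exact sequence gives $H^1(C,\cL_c)=A/(c-1)$, and
\[
H^1(C,\cL_c(m))=0\quad(m>0),\qquad H^0(C,\cL_c(m))=0\quad(m<0).
\]
By the K\"unneth formula, $H^1(X,\cL_c(m)\boxtimes\cO(m))$ is $A/(c-1)$ for $m=0$, and is zero for $m\neq0$.

The elements of $W_c$ are sections of $\cL_c(1)\boxtimes\cO(1)$, and they generate it.
So the sheaf of the graded $A[W_1]$-module $M$ is $\bigoplus_{n\geq0}(\cL_{a^nb}\boxtimes\cO)y^n$.
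The formula now follows from (\ref{cech.eq}).
The ideals $(a^nb-1)$ are distinct primes of height one in $A$, which proves the last assertion.
\end{proof}

\begin{remark}
Proposition~\ref{example} shows that the bound two on the cohomological dimension in \cite{HKM} is sharp.
It also fits the graded setting of \cite[section~5]{HO}.
Regrade $R$ by giving $y$ the degree $-1$.
Then $R$ is generated in degree one over $R_0=A[yW_a]$, we have $I=R_+$, and
\[
H^2_{R_+}(M)_{-n}\cong A/(a^nb-1)\qquad(n\geq0).
\]
Localizing $R_0$ at the maximal ideal generated by $a-1$, $b-1$, and $yW_a$ does not change these modules.
Thus closedness of support already fails for the irrelevant ideal of a standard graded ring over a local ring.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDM} G.~Baumslag, E.~Dyer, and C.~F. Miller III, On the integral homology of finitely presented groups, {\em Topology} {\bf 22} (1983), 27--46.

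\bibitem{BL} M.~P. Brodmann and A.~Lashgari Faghani, A finiteness result for associated primes of local cohomology modules, {\em Proc. Amer. Math. Soc.} {\bf 128} (2000), 2851--2853.

\bibitem{BH} W.~Bruns and J.~Herzog, {\em Cohen--Macaulay Rings}, revised edition, Cambridge (1998).

\bibitem{CCHS} M.~Chardin, S.~D. Cutkosky, J.~Herzog, and H.~Srinivasan, Duality and tameness, {\em Michigan Math. J.} {\bf 57} (2008), 137--155.

\bibitem{CH} S.~D. Cutkosky and J.~Herzog, Failure of tameness for local cohomology, {\em J. Pure Appl. Algebra} {\bf 211} (2007), 428--432.

\bibitem{Deligne} P.~Deligne, Cohomologie des intersections compl\`etes, Expos\'e~XI in {\em SGA 7 II}, Lecture Notes in Math. {\bf 340}, Springer (1973).

\bibitem{EG} E.~G. Evans and P.~A. Griffith, Local cohomology modules for normal domains, {\em J. London Math. Soc.} (2) {\bf 19} (1979), 277--284.

\bibitem{GZ} M.~Gintz and W.~Zhang, Koszul cohomology and support of local cohomology modules of complete intersections, preprint (2024).

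\bibitem{GW} S.~Goto and K.~Watanabe, On graded rings, I, {\em J. Math. Soc. Japan} {\bf 30} (1978), 179--213.

\bibitem{Hartshorne} R.~Hartshorne, Affine duality and cofiniteness, {\em Invent. Math.} {\bf 9} (1970), 145--164.

\bibitem{HO} M.~Hashimoto and M.~Ohtani, Equivariant Matlis and the local duality, arXiv:0906.3628.

\bibitem{Higman} G.~Higman, Subgroups of finitely presented groups, {\em Proc. Roy. Soc. London Ser. A} {\bf 262} (1961), 455--475.

\bibitem{Hochster} M.~Hochster, Finiteness properties and numerical behavior of local cohomology, {\em Comm. Algebra} {\bf 47} (2019).

\bibitem{HN} M.~Hochster and L.~N\'u\~nez-Betancourt, Support of local cohomology modules over hypersurfaces and rings with FFRT, {\em Math. Res. Lett.} {\bf 24} (2017), 401--420.

\bibitem{Huneke} C.~Huneke, Problems on local cohomology, in {\em Free Resolutions in Commutative Algebra and Algebraic Geometry}, Jones and Bartlett (1992), 93--108.

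\bibitem{HKM} C.~Huneke, D.~Katz, and T.~Marley, On the support of local cohomology, {\em J. Algebra} {\bf 322} (2009), 3194--3211.

\bibitem{HS} C.~Huneke and R.~Y. Sharp, Bass numbers of local cohomology modules, {\em Trans. Amer. Math. Soc.} {\bf 339} (1993), 765--779.

\bibitem{Katzman} M.~Katzman, An example of an infinite set of associated primes of a local cohomology module, {\em J. Algebra} {\bf 252} (2002), 161--166.

\bibitem{KZ} M.~Katzman and W.~Zhang, The support of local cohomology modules, {\em Int. Math. Res. Not.} (2018), 7137--7155.

\bibitem{KS} O.~G. Kharlampovich and M.~V. Sapir, Algorithmic problems in varieties, {\em Internat. J. Algebra Comput.} {\bf 5} (1995), 379--602.

\bibitem{Kleiman} S.~L. Kleiman, Geometry on Grassmannians and applications to splitting bundles and smoothing cycles, {\em Publ. Math. IH\'ES} {\bf 36} (1969), 281--297.

\bibitem{Ly1} G.~Lyubeznik, Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra), {\em Invent. Math.} {\bf 113} (1993), 41--55.

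\bibitem{Ly2} G.~Lyubeznik, $F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$, {\em J. Reine Angew. Math.} {\bf 491} (1997), 65--130.

\bibitem{MM} E.~W. Mayr and A.~R. Meyer, The complexity of the word problems for commutative semigroups and polynomial ideals, {\em Adv. Math.} {\bf 46} (1982), 305--329.

\bibitem{MR} A.~R. Meyer and D.~M. Ritchie, The complexity of loop programs, in {\em Proc. 22nd ACM National Conference} (1967), 465--469.

\bibitem{Minsky} M.~L. Minsky, {\em Computation: Finite and Infinite Machines}, Prentice-Hall (1967).

\bibitem{Rao} A.~P. Rao, Liaison among curves in $\PP^3$, {\em Invent. Math.} {\bf 50} (1979), 205--217.

\bibitem{Rogers} H.~Rogers, Jr., {\em Theory of Recursive Functions and Effective Computability}, McGraw-Hill (1967).

\bibitem{Singh} A.~K. Singh, $p$-torsion elements in local cohomology modules, {\em Math. Res. Lett.} {\bf 7} (2000), 165--176.

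\bibitem{SS} A.~K. Singh and I.~Swanson, Associated primes of local cohomology modules and of Frobenius powers, {\em Int. Math. Res. Not.} (2004), 1703--1733.

\bibitem{Walther} U.~Walther, Algorithmic computation of local cohomology modules and the local cohomological dimension of algebraic varieties, {\em J. Pure Appl. Algebra} {\bf 139} (1999), 303--321.

\end{thebibliography}

\end{document}
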